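\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fr}{\mathfrak r}
\newcommand{\dd}{\mathrm d}
\newcommand{\ru}{\mathrm u}
\newcommand{\rs}{\mathrm s}
\newcommand{\one}{\mathbf 1}
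\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[The Dirichlet-Pauli operator in dimension three]{Semiclassical spectrum\\ of the Dirichlet-Pauli operator\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the lowest eigenvalues of the semiclassical Dirichlet-Pauli operator on a bounded Lipschitz domain of $\RR^3$ are governed by the dynamics of the magnetic field lines. The field does not vanish, and no symmetry is assumed. Unless closed field lines fill an open set, these eigenvalues equal $h^2(\pi^2/L^2+o(1))$, where $L\in(0,+\infty]$ is the length of the longest field line in the domain. When the trapped field lines form a hyperbolic set, possibly a fractal one, they are equivalent to $\pi^2\mu^2h^2/|\ln h|^2$, where $\mu$ is the smallest Lyapunov exponent. When closed lines do fill an open set, an example shows that the Aharonov-Bohm effect can appear in the leading term.
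\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A non-relativistic particle of spin $1/2$, confined to a bounded open set $\Omega$ and subject to a magnetic field $B=\curl A$, evolves according to
\[
ih\partial_t\Psi=\cP_h\Psi,\qquad \cP_h=[\sigma\cdot(-ih\nabla-A)]^2,
\]
with Dirichlet conditions on $\partial\Omega$. Here $h>0$ is the semiclassical parameter and $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ are the Pauli matrices. We write $\lambda_1(h)\leq\lambda_2(h)\leq\cdots$ for the eigenvalues of $\cP_h$, repeated according to multiplicity.

In the plane, the first eigenvalues are exponentially small and are described by a scalar potential $\phi$ solving $\Delta\phi=B$. On an annulus, Lavigne Bon \cite{LB} has computed their leading term for radial fields, and found that it oscillates with the circulation of $A$.

The present article treats the physical dimension three, where there is no scalar potential and the direction of $B$ varies. The answer is of a different nature. Informally, we prove that for every fixed $k$
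\[
\lambda_k(h)=\frac{\pi^2h^2}{L_h^2}\,(1+o(1)),
\]
which is the ground state energy of a free particle on a segment of length $L_h$. This length is the largest distance over which the particle can follow the field lines without leaving $\Omega$. If the field lines have bounded lengths, $L_h$ is the supremum of these lengths. If some lines stay in $\Omega$ forever but are unstable, a wave packet of width $\sqrt h$ is eventually expelled, and $L_h=|\ln h|/\mu$, where $\mu$ is the weakest rate of instability.

\subsection{Hypotheses and definitions}

\begin{assumption}\label{ass}
The open set $\Omega\subset\RR^3$ is bounded and Lipschitz, $A\in C^\infty(\overline\Omega,\RR^3)$, and $B=\curl A$ vanishes nowhere on $\overline\Omega$.
\end{assumption}

\subsubsection{The operator}
We extend $A$ to an element of $C_c^\infty(\RR^3,\RR^3)$ and set
\[
\Pi=-ih\nabla-A,\qquad D=\sigma\cdot\Pi,\qquad\text{so that}\quad D^2=\Pi^2-h\,\sigma\cdot B .
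\]
The operator $D$ is self-adjoint on $H^1(\RR^3,\CC^2)$. The Dirichlet-Pauli operator $\cP_h$ is defined by the form $\|Du\|^2$ on $H^1_0(\Omega,\CC^2)$. Elements of this space are extended by zero.

\subsubsection{The field lines}
Let $b=B/|B|$. A \emph{field line} is an integral curve of $b$. Choose $\chi_0\in C_c^\infty(\{B\neq0\},[0,1])$ equal to $1$ on a compact neighborhood $\mathcal N$ of $\overline\Omega$, and let $\Phi_t$ be the flow of $X=\chi_0b$. We also write $Xf=X\cdot\nabla f$. The maximal length and the trapped set are
\begin{align*}
L&=\sup\{\ell>0:\ \Phi_{[0,\ell]}(x)\subset\Omega\text{ for some }x\}\in(0,+\infty],\\
K&=\{x:\ \Phi_t(x)\in\overline\Omega\text{ for all }t\in\RR\}.
\end{align*}
The flow of $b$ preserves the flux form $\dd A$ and the measure $|B|\,\dd x$. In particular, the linearized return map of a closed field line has determinant $1$.

The set $K$ is \emph{hyperbolic} if there is a continuous invariant splitting into lines $\RR^3=\RR b(z)\oplus E^\ru(z)\oplus E^\rs(z)$, $z\in K$, such that $\dd\Phi_t|_{E^\rs}$ and $\dd\Phi_{-t}|_{E^\ru}$ decay exponentially as $t\to+\infty$. If moreover $\emptyset\neq K\subset\Omega$, then $K$ contains closed lines, and we set
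\[
\mu=\inf_{\gamma\subset K\text{ closed}}\frac{\ln|\Lambda_\gamma|}{\ell_\gamma}>0 ,
\]
where $\ell_\gamma$ is the length of $\gamma$ and $\Lambda_\gamma$ is the expanding eigenvalue of its linearized return map.

\subsection{Results and discussion}

The closest earlier results are the following.

\begin{enumerate}
\item In dimension two, the exponential rate of $\lambda_1(h)$ was studied by Ekholm, Kova\v r\'\i k and Portmann \cite{EKP}, and found for positive fields by Helffer and Sundqvist \cite{HS1,HS2}; see \cite{HKS} for fields changing sign. The prefactor was analyzed by Barbaroux, Le Treust, Raymond and Stockmeyer \cite{BLRS} on simply connected domains, and in \cite{LB} on an annulus.

\item In dimension three with a \emph{constant} field, variables separate in a cylinder. By comparison with a cylinder, $\lambda_1(h)\geq\pi^2h^2/H^2$, where $H$ is the height of $\Omega$ in the direction of $B$; see Baur \cite[Lemma 3.2]{Baur}. For fields of variable direction, Erd\H os and Solovej \cite{ES} proved Lieb-Thirring inequalities. Savale \cite{Sav1,Sav2} obtained a Weyl law and a trace formula for the magnetic Dirac operator on closed contact manifolds, where the field lines enter as Reeb orbits. These results concern sums or numbers of eigenvalues. Individual eigenvalues are known for the spinless magnetic Laplacian \cite{HKRV}, where they are governed by the wells of $|B|$. To our knowledge, the asymptotics of $\lambda_1(h)$ was not known for general fields in $\RR^3$.

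\item The scale $h/|\ln h|$ is familiar in the study of unstable trapping. It appears in resolvent lower bounds \cite{BBR} and in logarithmic quasimodes \cite{EN}. For fractal trapped sets, estimates in the opposite direction rest on the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD}; see \cite{DJN,Vac}. Here we need the exact constant at this scale.
\end{enumerate}

Our main result is the following.

\begin{theorem}\label{thm}
Let Assumption \ref{ass} hold and fix $k\in\NN^*$. As $h\to0$:
\begin{enumerate}[label=\rm(\roman*)]
\item If the closed field lines contained in $\Omega$ cover no nonempty open set, then
\[
\lambda_k(h)=h^2\Big(\frac{\pi^2}{L^2}+o(1)\Big).
\]
\item If $K$ is nonempty, contained in $\Omega$ and hyperbolic, then
\[
\lambda_k(h)=\frac{\pi^2\mu^2h^2}{|\ln h|^2}\,(1+o(1)).
\]
\item Suppose that $\Omega$ contains a closed field line whose linearized return map is conjugate to the rotation of angle $2\pi\alpha$, with $\dist(n\alpha,\ZZ)\geq C^{-1}n^{-d}$ for some $C,d>0$ and all $n\geq1$. Then $\lambda_k(h)=O(h^{2+c})$ for some $c>0$.
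\end{enumerate}
\end{theorem}

\begin{remark}
In (i) and (ii) the leading term depends only on the direction of $B$. It involves neither $|B|$ nor the circulations of $A$. The hypothesis of (i) holds as soon as there are at most countably many closed lines, and field lines may be tangent to $\partial\Omega$. For a constant field, (i) replaces the height $H$ by the length of the longest vertical segment contained in $\Omega$.
\end{remark}

\begin{remark}
Let $(\varrho,\vartheta,x_3)$ be cylindrical coordinates. The simplest instance of (ii) is the field with an X-line
\[
B=\varrho^{-1}\big(e_\vartheta-a(\varrho-\varrho_0)e_\varrho+ax_3e_3\big),\qquad a>0,
\]
in a solid torus around the circle $\{\varrho=\varrho_0,\ x_3=0\}$. Then $K$ is this circle and $\mu=a$. Chaotic instances are obtained by taking for $\Omega$ an isolating neighborhood of a horseshoe of the field line flow. No condition on the dimension of $K$ is needed.
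\end{remark}

The hypothesis of (i) cannot be dropped, because of the Aharonov-Bohm effect \cite{AB}. The next statement is a three-dimensional counterpart of the oscillations found in \cite{LB}.

\begin{proposition}\label{prop.torus}
Let Assumption \ref{ass} hold. Suppose that $\Omega$ is a solid of revolution whose closure does not meet the axis, and that
$A=A_\varrho(\varrho,x_3)e_\varrho+A_3(\varrho,x_3)e_3+\frac{\mathsf F}{2\pi\varrho}e_\vartheta$ with $\mathsf F\in\RR$. Then
\[
\lambda_k(h)=h^2\Big(\varrho_{\max}^{-2}\,\dist\big(\tfrac{\mathsf F}{2\pi h},\,\ZZ+\tfrac12\big)^2+o(1)\Big),\qquad\varrho_{\max}=\sup_\Omega\varrho .
\]
\end{proposition}

We do not treat fields with zeros, and we do not determine the true order of $\lambda_k(h)$ in case (iii). The proof of Theorem \ref{thm} is organized as follows.

\begin{enumerate}[label=\roman*.]
\item In Section \ref{sec.tools} we show that a state of energy $O(h^2)$ has its spin aligned with $B$ up to $O(\sqrt h)$. A commutator then gives a lower bound on the energy in terms of a Riccati inequality along the field lines. It is useful for test functions varying at scales larger than $\sqrt h$.

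\item In Section \ref{sec.proof} we deduce the theorem from an upper bound and from two non-concentration estimates at the scale $\sqrt h$. The upper bound is proved in Section \ref{sec.upper} by averaging a wave packet in time, as in \cite{BBR,EN}. The test function for (ii) is built from a logarithmic escape function of the kind used in \cite{SZ}.

\item Non-concentration near $\partial\Omega$ is proved in Section \ref{sec.boundary} with Hadamard's three circles theorem. Non-concentration near $K$ is proved in Section \ref{sec.trapped}. We reduce $D$ to the lowest Landau level in a frame moving with the field lines, and apply the fractal uncertainty principle. This is done over bounded lengths only, so that continuity of the stable and unstable laminations suffices.
\end{enumerate}

\section{Spin polarization and transport}\label{sec.tools}

Throughout, $0<h\leq1$ and scalar products are antilinear on the left. We write $S(\delta)$ for the closed $\delta$-neighborhood of a set $S$.

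\subsection{Elliptic estimate}

\begin{notation}
On $\mathcal N$ let $P_\pm=\frac12(1\pm\sigma\cdot b)$ and $u_\pm=P_\pm u$. To a spinor $u$ we associate the density
\[
\fe=h|u|^2+|\Pi u|^2+|u_-|^2+h^{-1}|\Pi u_-|^2+h^{-1}|Du|^2 .
\]
\end{notation}

\begin{lemma}\label{lem.spin}
If $u\in H^1(\RR^3,\CC^2)$ is supported in $\mathcal N$, then
\[
\int\fe\leq C\big(h\|u\|^2+h^{-1}\|Du\|^2\big).
\]
In particular, $\|Du\|=O(h)\|u\|$ implies $\|u_-\|=O(\sqrt h)\|u\|$.
\end{lemma}

\begin{proof}
We use $\langle Du,Dv\rangle=\langle\Pi u,\Pi v\rangle-h\langle u,\sigma\cdot B\,v\rangle$. The choice $v=u$ gives $\|\Pi u\|\leq\|Du\|+C\sqrt h\|u\|$. Now take $v=u_-$. Since $[\Pi,P_-]=O(h)$, we have $\Pi u_-=P_-\Pi u_-+O(h)u_-$ and $P_-\Pi u=\Pi u_-+O(h)u$. Hence
\[
\|\Pi u_-\|^2+h\int|B||u_-|^2\leq\|Du\|\|Du_-\|+Ch\|u\|\|\Pi u_-\|+Ch\|\Pi u\|\|u_-\| .
\]
As $|Du_-|\leq\sqrt3|\Pi u_-|$, it follows that
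\[
\|\Pi u_-\|+\sqrt h\|u_-\|\leq C\big(\|Du\|+h\|u\|+\sqrt h\|\Pi u\|\big)\leq C\big(\|Du\|+h\|u\|\big).\qedhere
\]
\end{proof}

We will need to freeze the spin axis. Let $P^0_\pm$ be complementary orthogonal projections depending on $x$ with bounded gradient. At a point where $|P^0_--P_-|\leq N\sqrt h$, with $N\geq1$, the Leibniz rule gives
\begin{equation}\label{eq.frozen}
|P^0_-u|+h^{-1/2}|\Pi P^0_-u|+h^{-1/2}|DP^0_+u|\leq CN\fe^{1/2}.
\end{equation}

\subsection{A Riccati inequality}

Since $P_+(\sigma\cdot\xi)P_+=(b\cdot\xi)P_+$, every real Lipschitz function $f$ satisfies
\begin{equation}\label{eq.current}
\tfrac ih[D,f]=\sigma\cdot\nabla f,\qquad \big|u^*(\sigma\cdot\nabla f)u-(Xf)|u|^2\big|\leq C|\nabla f||u||u_-|\quad\text{on }\mathcal N.
\end{equation}

\begin{lemma}\label{lem.riccati}
For $f$ real and Lipschitz on $\overline\Omega$ and $u\in H^1_0(\Omega,\CC^2)$,
\[
h^{-2}\|Du\|^2\geq\int(Xf-f^2)|u|^2-C\|\nabla f\|_\infty\|u\|\|u_-\| .
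\]
\end{lemma}

\begin{proof}
We have $\int u^*(\sigma\cdot\nabla f)u=-\frac2h\Im\langle Du,fu\rangle\leq h^{-2}\|Du\|^2+\|fu\|^2$. Now use \eqref{eq.current}.
\end{proof}

The test functions $f$ will be tangents of functions that increase along the field lines. The next lemma provides such functions.

\begin{lemma}\label{lem.clock}
Let $\chi:\RR^3\to[0,1]$ be Lipschitz and $\ell>0$. Set
\[
m_\pm(t,x)=\min_{0\leq s\leq t}\chi(\Phi_{\pm s}x),\qquad G_{\chi,\ell}(x)=\frac12\int_0^\ell\big(m_-(t,x)-m_+(t,x)\big)\dd t .
\]
Then $|\nabla G_{\chi,\ell}|\leq C_\ell\|\nabla\chi\|_\infty$, and in the interior of $\{\chi=1\}$
\[
XG_{\chi,\ell}=1-\tfrac12\big(m_-(\ell,\cdot)+m_+(\ell,\cdot)\big).
\]
\end{lemma}

\begin{proof}
The Lipschitz bound is clear. For $x$ in the interior of $\{\chi=1\}$ and small $\tau>0$, we have $\int_0^\ell m_\mp(t,\Phi_{\pm\tau}x)\dd t=\tau+\int_0^{\ell-\tau}m_\mp(t,x)\dd t$. Differentiate at $\tau=0$.
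\end{proof}

\section{Proof of Theorem \ref{thm}}\label{sec.proof}

\begin{definition}
An \emph{$r$-path} of duration $\tau$ is a Lipschitz map $c:[0,\tau]\to\RR^3$ such that $\int_0^\tau|\dot c-X(c)|\dd t<r$.
\end{definition}

The following three statements are proved in Section \ref{sec.upper}, in Sections \ref{sec.boundary} and \ref{sec.trapped}, and in Appendix \ref{app.dyn}, respectively.

\begin{proposition}\label{prop.upper}
Let $\cC\subset\Omega$ be compact. Let $T,r>0$ and $x_1,\dots,x_k\in\cC$ depend on $h$, with $\inf_hT>0$ and $T^4\sqrt h/r\to0$. Assume that for every small $\eps>0$, and for $h$ small enough, the arcs $\gamma_j=\Phi_{[-\eps,\eps]}(x_j)$ have the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item Every $r$-path of duration at most $T$ that starts or ends on some $\gamma_j$ lies in $\cC$.
\item If a $2r$-path in $\cC$ of duration $\tau\leq2T$ goes from $\gamma_j$ to $\gamma_{j'}$, then $j=j'$ and $\tau\leq4\eps$.
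\end{enumerate}
Then $\limsup_{h\to0}\,(2T)^2h^{-2}\lambda_k(h)\leq\pi^2$.
\end{proposition}

\begin{proposition}\label{prop.nc}
Let $u=u_h\in H^1_0(\Omega,\CC^2)$ with $\|u\|=1$, and fix $M\geq1$.
\begin{enumerate}[label=\rm(\arabic*)]
\item If $\|Du\|=O(h)$, then $\int_{\partial\Omega(M\sqrt h)}|u|^2=O(h^{2/3})$.
\item If $K\subset\Omega$ is hyperbolic and $\|Du\|=o(h)$, then $\int_{K(M\sqrt h)}|u|^2=o(1)$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem.escape}
Let $K$ be as in Theorem \ref{thm} {\rm(ii)} and $0<\mu'<\mu$. There is $C>0$ such that, for each $\delta\in(0,\frac12)$, some real Lipschitz function $G$ satisfies
\[
|G|\leq|\ln\delta|+C,\quad|\nabla G|\leq C/\delta,\quad XG\geq0\ \text{ in }\Omega,\qquad XG\geq\mu'\ \text{ in }\Omega\setminus K(C\delta).
\]
\end{lemma}

Since $\lambda_k\geq\lambda_1$, it is enough to prove the upper bounds for $\lambda_k$ and the lower bounds for $\lambda_1$. In this section $u$ denotes a normalized ground state.

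\subsection{Proof of (i)}

\emph{Upper bound.} Fix $T<T'<L/2$. The points $x$ with $\Phi_{[-T',T']}(x)\subset\Omega$ form a nonempty open set. In this set we can choose $x_1,\dots,x_k$ so that none lies on a closed line contained in $\Omega$, and none lies on the arc $\Phi_{[-2T',2T']}$ through another. Let $\cC\subset\Omega$ be a compact neighborhood of the arcs $\Phi_{[-T',T']}(x_j)$, and let $r=h^{1/4}$. By Gronwall's lemma, $2r$-paths of bounded duration converge to field lines as $h\to0$. So (a) and (b) hold for $\eps<T'-T$. Letting $T\to L/2$ gives $\limsup h^{-2}\lambda_k\leq\pi^2/L^2$.

\emph{Lower bound.} We may assume $L<\infty$. By the upper bound and Lemma \ref{lem.spin}, $\|u_-\|\leq C\sqrt h$. Fix $\ell>L$ and $M\geq1$, and put
\[
\delta=M\sqrt h,\qquad\chi=\min\big(1,\dist(\cdot,\RR^3\setminus\Omega)/\delta\big),\qquad G=G_{\chi,\ell}.
\]
We have $m_\pm(t,\cdot)=0$ for $t>L$. Hence $|G|\leq L/2$, and $XG=1$ on $\Omega\setminus\partial\Omega(\delta)$. The function $f=\frac\pi\ell\tan\frac{\pi G}\ell$ is bounded, $|\nabla f|\leq C/\delta$, and $Xf-f^2=\pi^2/\ell^2$ on $\Omega\setminus\partial\Omega(\delta)$. Lemma \ref{lem.riccati} gives
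\[
h^{-2}\lambda_1\geq\frac{\pi^2}{\ell^2}-\frac C\delta\int_{\partial\Omega(\delta)}|u|^2-\frac CM ,
\]
with $C$ independent of $M$ and $h$. By Proposition \ref{prop.nc} (1), the middle term is $O(h^{1/6})$. Let $h\to0$, then $M\to\infty$, then $\ell\to L$.

\subsection{Proof of (ii)}

\emph{Upper bound.} Let $\gamma\subset K$ be a closed line, $\mu_0=\ln|\Lambda_\gamma|/\ell_\gamma$, $\eta\in(0,\frac1{10})$ and $\mu_\pm=(1\pm\eta)\mu_0$. The local stable manifold of $\gamma$ is a smooth surface tangent to $b$. Let $n$ be its unit normal and $p_0$ the distance to it. Then $Xp_0=(a+O(\dist(\cdot,\gamma)))p_0$, where $a=n\cdot(\dd b)n$ has mean $\mu_0$ on $\gamma$. Put $p=e^\psi p_0$, where $\psi$ is smooth and $X\psi=\mu_0-a$ on $\gamma$. Define $q$ in the same way from the unstable manifold. In a thin compact tube $\cC\subset\Omega$ around $\gamma$,
\[
\mu_-p\leq Xp\leq\mu_+p,\qquad\mu_-q\leq-Xq\leq\mu_+q,\qquad p+q\asymp\dist(\cdot,\gamma).
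\]
Along a $2r$-path in $\cC$, the values $p(t)$ and $q(t)$ therefore satisfy
\begin{equation}\label{eq.pq}
e^{\mu_-t}(p(0)-Cr)\leq p(t)\leq e^{\mu_+t}(p(0)+Cr),\qquad q(t)\leq q(0)+Cr .
\end{equation}
The same holds in reversed time with $p$ and $q$ exchanged. Take
\[
r=h^{1/2-\eta},\qquad\rho=h^{1/2-2\eta},\qquad T=(\tfrac12-3\eta)|\ln h|/\mu_+ ,
\]
and choose $x_j$ with $p(x_j)=q(x_j)=2^j\rho$. On $\gamma_j$, both $p$ and $q$ lie between $2^j\rho e^{-\mu_+\eps}$ and $2^j\rho e^{\mu_+\eps}$. By \eqref{eq.pq}, the paths in (a) satisfy $p+q=O(h^\eta)$, so (a) holds. For a path as in (b), the lower bound on $p$ forces $j'\geq j$ and the upper bound on $q$ forces $j'\leq j$. The bound on $p$ then gives $\mu_-\tau\leq2\mu_+\eps+o(1)$, so (b) holds. Proposition \ref{prop.upper} yields
\[
\limsup_{h\to0}h^{-2}|\ln h|^2\lambda_k\leq\pi^2\mu_+^2/(1-6\eta)^2 .
\]
Let $\eta\to0$ and take the infimum over $\gamma$.

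\emph{Lower bound.} We now know that $\|Du\|=o(h)$, and so $\|u_-\|\leq C\sqrt h$. Fix $0<\mu'<\mu$, $\eta\in(0,1)$ and $M\geq1$. Take $G$ from Lemma \ref{lem.escape} with $\delta=M\sqrt h$, and put
\[
\omega=\frac{(1-\eta)\pi}{2|\ln\delta|},\qquad f=\mu'\omega\tan(\omega G).
\]
For small $h$ we have $|\omega G|\leq(1-\frac\eta2)\frac\pi2$, hence $|\nabla f|\leq C\omega^2/\delta$. Moreover $Xf-f^2\geq\mu'^2\omega^2$ outside $K(C\delta)$, and $Xf-f^2\geq-C\omega^2$ in all of $\Omega$. By Lemma \ref{lem.riccati},
\[
h^{-2}\lambda_1\geq\omega^2\Big(\mu'^2-C\int_{K(C\delta)}|u|^2-\frac CM\Big),
\]
with $C$ independent of $M$ and $h$. The integral tends to $0$ by Proposition \ref{prop.nc} (2), and $\omega\sim(1-\eta)\pi/|\ln h|$. Let $h\to0$, then $M\to\infty$, and finally $\eta\to0$ and $\mu'\to\mu$.

\subsection{Proof of (iii)}

Let $\ell$ be the length of the closed line and $\omega=2\pi\alpha/\ell$. By Floquet's theorem, a thin compact tube $\cC\subset\Omega$ around it has coordinates $(s,\zeta)\in\RR/\ell\ZZ\times\CC$ in which $Xs=1+O(|\zeta|)$ and $X\zeta=i\omega\zeta+O(|\zeta|^2)$. Take $\rho=h^{1/5}$, $r=\rho^2$, $x_j=(0,j\rho)$ and $T=h^{-c/2}$, with $c>0$ small.

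Consider a $2r$-path of duration at most $2T$ that starts or ends on $\gamma_j$, and lift $s$ to $\RR$. Along this path $\zeta e^{-i\omega s}$ varies by $O(T\rho^2)$. This gives (a). If the path goes from $\gamma_j$ to $\gamma_{j'}$ after $n$ turns, then $j'e^{-2\pi in\alpha}=j+O(T\rho)$ and $|n|\leq CT$. For $c$ small this forces $j=j'$ and $n=0$, hence $\tau\leq2\eps+o(1)$. So (b) holds. Also $T^4\sqrt h/r=h^{1/10-2c}\to0$. Proposition \ref{prop.upper} gives $\lambda_k=O(h^{2+c})$.\qed

\section{Upper bound}\label{sec.upper}

We prove Proposition \ref{prop.upper}. Fix a small $\eps>0$. Let $a(s)=\eps^{-1/2}a_0(s/\eps)$, where $0\leq a_0\in C_c^\infty(-1,1)$ and $\int a_0^2=1$. Let $U(t)=e^{-itD/h}$.

\subsection{Wave packets}

\begin{lemma}\label{lem.packet}
There are spinors $w_j$ with $\|w_j\|=1+o(1)$, $\|Dw_j\|\leq C_\eps h$ and $\int\dist(\cdot,\gamma_j)|w_j|^2\leq C\sqrt h$, such that
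\[
\langle w_j,U(t)w_j\rangle=\int a(s)a(s-t)\dd s+O(\eps)+o(1)\qquad\text{for }|t|\leq4\eps .
\]
The constant in $O(\eps)$ does not depend on $\eps$.
\end{lemma}

\begin{proof}
Near the arc $\gamma(s)=\Phi_s(x_j)$, $|s|\leq5\eps$, write $x=\gamma(s)+y$ with $y\perp\gamma'(s)$. Let $\beta(s)=|B(\gamma(s))|$. The homotopy formula for the retraction $y\mapsto ty$ provides $\theta$ with
\[
A=\nabla\theta+\tfrac12\beta\,\gamma'\times y+O(|y|^2).
\]
Let $\zeta(s)$ be a smooth unit spinor with $(\sigma\cdot\gamma')\zeta=\zeta$, and set
\[
\psi=\sqrt{\beta/2\pi h}\;e^{i\theta/h}e^{-\beta|y|^2/4h}\zeta(s),
\]
multiplied by a fixed cutoff in $|y|$. Since $\sigma\cdot(iy-\gamma'\times y)\zeta=0$, the terms of first order in $y$ cancel. Thus $|D\psi|\leq C(h+|y|^2)|\psi|$, up to an exponentially small term due to the cutoff.

Put $v_t=a(s-t)\psi$ and $w_j=v_0$. As $\nabla s=(1+O(|y|))\gamma'$,
\[
(\partial_t+\tfrac ihD)v_t=a'(s-t)(\sigma\cdot\nabla s-1)\psi+\tfrac ih\,a(s-t)D\psi
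\]
has norm at most $C+o(1)$. By Duhamel's formula, $\|U(t)v_0-v_t\|\leq C|t|+o(1)$ for $|t|\leq4\eps$. The statements now follow by integrating the Gaussian in $y$.
\end{proof}

Put $w_j(t)=U(t)w_j$. For $t>0$, let $Z_j(t)$ be the set of end points of the $r$-paths of duration $t$ starting on $\gamma_j$. Let $Z_j(-t)$ be the set of starting points of those ending on $\gamma_j$. By (a), $Z_j(t)\subset\cC$ for $0<|t|\leq T$.

\begin{lemma}\label{lem.loc}
For $0<|t|\leq T$ we have $\|w_j(t)\|_{L^2(\RR^3\setminus Z_j(t))}\leq\eta$, where $\eta^2=C_\eps T\sqrt h/r$.
\end{lemma}

\begin{proof}
We treat $t>0$; negative times are symmetric. Let $V(t,x)$ be the infimum of $\int_0^t|\dot c-X(c)|$ over the Lipschitz paths from $\gamma_j$ to $x$. Modifying a path near its end shows that $V$ is $1$-Lipschitz in $x$. Reparametrizing shows that it is Lipschitz in $t$, and $V(0^+,\cdot)=\dist(\cdot,\gamma_j)$. Extending a path by the flow shows that $(\partial_t+X)V\leq0$.

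So $f=\max(0,1-V/r)$ vanishes outside $Z_j(t)$, and satisfies $|\nabla f|\leq1/r$ and $(\partial_t+X)f\geq0$. Since $\|Dw_j(t)\|=\|Dw_j\|\leq C_\eps h$, Lemma \ref{lem.spin} applied to a cutoff of $w_j(t)$ gives $\|P_-w_j(t)\|_{L^2(\cC)}\leq C_\eps\sqrt h$. By \eqref{eq.current},
\[
\frac{\dd}{\dd t}\int f|w_j(t)|^2=\int w_j(t)^*(\partial_tf+\sigma\cdot\nabla f)w_j(t)\geq-C_\eps\sqrt h/r .
\]
At $t=0$ we have $\int(1-f)|w_j|^2\leq C\sqrt h/r$. It remains to integrate in $t$.
\end{proof}

\subsection{Averaging in time}

Let $c_{j'j}(\tau)=\langle w_{j'},w_j(\tau)\rangle=\langle w_{j'}(-\tau/2),w_j(\tau/2)\rangle$. For $0<\tau\leq2T$, a common point of $Z_j(\tau/2)$ and $Z_{j'}(-\tau/2)$ would give a $2r$-path in $\cC$ from $\gamma_j$ to $\gamma_{j'}$. By (b) and Lemma \ref{lem.loc},
\begin{equation}\label{eq.corr}
|c_{j'j}(\tau)|\leq3\eta\quad\text{for }0<|\tau|\leq2T,\text{ unless }j=j'\text{ and }|\tau|\leq4\eps .
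\end{equation}
Note that $T^{3/2}\eta\to0$ by assumption.

Fix a real nonzero $\varphi_0\in C_c^\infty(-1,1)$ and put $\varphi(t)=\varphi_0(t/T)$. For a unit vector $\alpha\in\CC^k$, let $v=\sum_j\alpha_j\int\varphi(t)w_j(t)\dd t$. Then
\[
\|v\|^2=\sum_{j,j'}\overline{\alpha_{j'}}\alpha_j\int c_{j'j}(\tau)\Big(\int\varphi(t)\varphi(t+\tau)\dd t\Big)\dd\tau .
\]
The inner integral is bounded by $\|\varphi\|^2$ and equals $\|\varphi\|^2(1+O(|\tau|))$. By Lemma \ref{lem.packet} and \eqref{eq.corr},
\[
\|v\|^2=\|\varphi\|^2\Big(\eps\big(\textstyle\int a_0\big)^2+O(\eps^2)+o(1)\Big).
\]
An integration by parts gives $Dv=-ih\sum_j\alpha_j\int\varphi'(t)w_j(t)\dd t$. So $h^{-2}\|Dv\|^2$ is given by the same formula with $\varphi'$ in place of $\varphi$.

Finally, let $\chi\in C_c^\infty(\Omega,[0,1])$ equal $1$ near $\cC$. By Lemma \ref{lem.loc},
\[
\|(1-\chi)v\|+h^{-1}\|[D,\chi]v\|\leq CT\eta=o(T^{-1/2}).
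\]
This is negligible, because $\|v\|\asymp T^{1/2}$ and $h^{-1}\|Dv\|\asymp T^{-1/2}$ for fixed small $\eps$. The functions $\chi v$ thus span a $k$-dimensional subspace of $H^1_0(\Omega,\CC^2)$, and the min-max principle gives
\[
\limsup_{h\to0}T^2h^{-2}\lambda_k\leq(1+O(\eps))\|\varphi_0'\|^2/\|\varphi_0\|^2 .
\]
Let $\eps\to0$. The infimum of the last quotient over $\varphi_0$ is $\pi^2/4$.\qed

\section{Estimate near the boundary}\label{sec.boundary}

We prove Proposition \ref{prop.nc} (1). By Lemma \ref{lem.spin}, $\int\fe=O(h)$. Since $\Omega$ is Lipschitz, there is $c\in(0,1)$ with the following property for small $h$: each $x_0\in\partial\Omega$ is within $\sqrt h$ of a point $x_1$ such that the ball of center $x_1$ and radius $2c\sqrt h$ does not meet $\Omega$.

Choose the third axis along $b(x_1)$, write $x=x_1+\sqrt h\,(y_1,y_2,s)$, and let $z=y_1+iy_2$. Put
\[
\mathcal Q_\rho=\{|z|<\rho,\ |s|<\rho\},\qquad M'=M+2,\qquad R=M'^3/c^2 .
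\]
On $\mathcal Q_R$ we have $A=\nabla\theta+\frac12B(x_1)\times(x-x_1)+O(h)$ for some $\theta$. With $\beta=|B(x_1)|$, define the scalar function $w$ by
\[
P_+(x_1)u=e^{i\theta/h}e^{-\beta|z|^2/4}\,w\begin{pmatrix}1\\0\end{pmatrix}.
\]
Up to bounded invertible factors and terms $O(h)w$, the two components of $DP_+(x_1)u$ are $\sqrt h\,\partial_sw$ and $\sqrt h\,\partial_{\bar z}w$. So \eqref{eq.frozen} gives
\[
|P_-(x_1)u|+|\partial_sw|+|\partial_{\bar z}w|\leq C\fe^{1/2}\quad\text{on }\mathcal Q_R .
\]

Let $\cE=\|\fe^{1/2}\|_{L^2(\mathcal Q_R)}$. Average $w$ over $s$, and subtract the Cauchy transform of the $\partial_{\bar z}$-derivative of this average. By Poincar\'e's inequality, we obtain a holomorphic function $H$ on $\{|z|<R\}$ with $\|w-H\|_{L^2(\mathcal Q_R)}\leq C\cE$. Since $w=0$ on $\mathcal Q_c$, we have $\|H\|_{L^2(|z|<c)}\leq C\cE$.

The function $\ln\|H\|_{L^2(|z|<\rho)}$ is convex in $\ln\rho$, and $M'=c^{2/3}R^{1/3}$. Therefore
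\[
\|u\|^2_{L^2(\mathcal Q_{M'})}\leq C\big(\cE^2+\cE^{4/3}\|u\|_{L^2(\mathcal Q_R)}^{2/3}\big).
\]
Let $x_0$ run over a maximal $\sqrt h$-separated subset of $\partial\Omega$. The cylinders $\mathcal Q_{M'}$ cover $\partial\Omega(M\sqrt h)$, and the cylinders $\mathcal Q_R$ have bounded overlap. Summing and using H\"older's inequality,
\[
\int_{\partial\Omega(M\sqrt h)}|u|^2\leq C\int\fe+C\Big(\int\fe\Big)^{2/3}=O(h^{2/3}).\qed
\]

\section{Estimate near the trapped set}\label{sec.trapped}

We prove Proposition \ref{prop.nc} (2). Let $\fr=\fe+h^{-2}|Du|^2$. By Lemma \ref{lem.spin}, $\int\fr\to0$.

We introduce two parameters $T,R\geq1$, and will let $h\to0$, then $R\to\infty$, then $T\to\infty$. In this section $C$ and $c$ depend only on $B$ and $K$, and further dependence is shown by subscripts. The symbols $O(\cdot)$ and $o(1)$ may depend on $M,T,R$. All estimates are uniform in the base point $z\in K$.

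\subsection{Coordinates moving with the field lines}

Let $\gamma(s)=\Phi_s(z)$, $|s|\leq T$, and write $b_s=\gamma'(s)$ and $\beta(s)=|B(\gamma(s))|$. Let $e_1(s)$ and $e_2(s)$ be the orthogonal projections on $b_s^\perp$ of $\dd\Phi_s(z)e^\ru$ and $\dd\Phi_s(z)e^\rs$. Here $e^\ru\in E^\ru(z)$ is a unit vector, and $e^\rs\in E^\rs(z)$ is normalized so that
\[
\beta\,b_s\cdot(e_1\times e_2)=1 .
\]
This identity holds for all $s$, because the flow preserves $\dd A$. Let $(e_1^*,e_2^*)$ be the dual basis of $b_s^\perp$, and $\rho_j=|e_j|^{-1}$. The angles between $b$, $E^\ru$ and $E^\rs$ are bounded below. So, with constants independent of $T$,
\begin{equation}\label{eq.rho}
|e_j^*|\asymp\rho_j,\qquad\rho_1\rho_2\asymp1,\qquad\rho_1(s)\rho_2(s')\leq Ce^{-c(s-s')}\quad(s\geq s').
\end{equation}

We pull everything back by the immersion
\[
F(s,y)=F_z(s,y)=\gamma(s)+\sqrt h\,(y_1e_1+y_2e_2)
\]
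of $\cD=\{|s|\leq T,\ |y|\leq2h^{-1/8}\}$. It need not be injective. Since $e_j'-(\dd b)e_j$ is parallel to $b_s$, we have $\partial_sF=(1+O(\sqrt h|y|))\,b\circ F+O(h|y|^2)$. This has two consequences. First, in the coordinates $(s,y)$,
\begin{equation}\label{eq.lines}
b=(1+O(h^{3/8}))\partial_s+O(h^{1/4})\partial_y ,
\end{equation}
so that $y$ varies by $o(1)$ along a field line. Second,
\[
F^*\dd A=h\,(1+O(\sqrt h|y|))\,\dd y_1\wedge\dd y_2+O(h^{3/2}|y|^2)\,\dd s\wedge\dd y .
\]
The homotopy formula in $y$ then provides $\theta$ with
\[
F^*A=\dd\theta+h\,y_1\dd y_2+O(h^{3/2}|y|^2)\dd y+O(h^{3/2}|y|^3)\dd s .
\]

Put $\pi_1=-i\partial_{y_1}$ and $\pi_2=-i\partial_{y_2}-y_1$, and
\[
\ell_j=e_j^*\cdot(y_1e_1'+y_2e_2'),\qquad J=1+\sqrt h\,b_s\cdot(y_1e_1'+y_2e_2').
\]
Then $Jb_s=\partial_sF-\sum_j\ell_j\partial_{y_j}F$. Writing $\Pi=\sum_je_j^*(e_j\cdot\Pi)+b_s(b_s\cdot\Pi)$, we obtain
\begin{multline}\label{eq.D}
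e^{-i\theta/h}De^{i\theta/h}=\sum_j(\sigma\cdot e_j^*)\big(\sqrt h\,\pi_j+O(h|y|^2)\big)\\
+\frac hJ(\sigma\cdot b_s)\Big(-i\partial_s-\sum_j\ell_j\pi_j+O(\sqrt h|y|^3)\Big),
\end{multline}
where the remainders are multiplication operators. Differentiating the normalization of $e_1\times e_2$ gives $\sum_j\partial_{y_j}\ell_j=-\beta'/\beta$.

\subsection{Reduction to the lowest Landau level}

Let $\zeta_\pm(s)$ be smooth unit spinors with $(\sigma\cdot b_s)\zeta_\pm=\pm\zeta_\pm$, and write
\[
e^{-i\theta/h}u\circ F=v_+\zeta_++v_-\zeta_- .
\]
Put $n_j=\langle\zeta_-,(\sigma\cdot e_j^*)\zeta_+\rangle$ and $d_s=n_1\pi_1+n_2\pi_2$. Then $|n_j|=|e_j^*|$ and $\Im(\bar n_1n_2)=\beta$, so that $[d_s,d_s^*]=2\beta$. Let $w$ be the product of $v_+$ by a cutoff $\chi_1(h^{1/8}y)$, where $\chi_1$ takes values in $[0,1]$, equals $1$ on $\{|y|\leq1\}$ and is supported in $\{|y|<2\}$.

\begin{lemma}\label{lem.model}
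There are functions $\kappa(s)$ and $\mathcal Z,\cR_1,\cR_2$, the last three supported in $\cD$, such that
\[
d_sw=\cR_1,\qquad\partial_sw=\kappa w+d_s^*\mathcal Z+\cR_2,\qquad\Re\kappa=\frac{\beta'}{2\beta},
\]
and $|v_-|+|\cR_1|+|\cR_2|\leq C_T\langle y\rangle^5\,\fr^{1/2}\circ F$ on $\cD$.
\end{lemma}

\begin{proof}
We omit the composition with $F$. We apply \eqref{eq.frozen} to the projections on $\zeta_\pm(s)$, with $N=C_T\langle y\rangle$, and use $\sqrt h|u|\leq\fe^{1/2}$. The first two terms of \eqref{eq.frozen} give
\[
|v_-|\leq C_T\langle y\rangle\fe^{1/2},\qquad|\pi_jv_-|\leq C_T\langle y\rangle^2\fe^{1/2}.
\]
By \eqref{eq.D}, the $\zeta_-$-component of $DP^0_+u$ is $\sqrt h\,d_sv_++O(h\langle y\rangle^2)v_+$. So the third term gives $|d_sv_+|\leq C_T\langle y\rangle^2\fe^{1/2}$.

Now take the $\zeta_+$-component of $Du$ in \eqref{eq.D} and multiply it by $J/h$. The bounds on $v_-$ and $\pi_jv_-$ yield
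\[
\Big|\Big(-i\partial_s-\sum_j\ell_j\pi_j+c_0\Big)v_++h^{-1/2}d_s^*v_-\Big|\leq C_T\langle y\rangle^3\fr^{1/2},
\]
where $c_0=-i\langle\zeta_+,\zeta_+'\rangle$ is real. Write $\pi_j=a_jd_s+\bar a_jd_s^*$ with $a_j=a_j(s)\in\CC$. Then
\[
\sum_j\ell_j\pi_j=\Big(\sum_ja_j\ell_j\Big)d_s+d_s^*\Big(\sum_j\bar a_j\ell_j\Big)+c_1,\qquad c_1(s)=\sum_j\bar a_j[\ell_j,d_s^*].
\]
The constants $[\ell_j,d_s]$ and $-[\ell_j,d_s^*]$ are complex conjugates. Hence $2i\Im c_1=\sum_j[\ell_j,\pi_j]=-i\beta'/\beta$. This proves the two equations for $v_+$, with
\[
\kappa=i(c_1-c_0),\qquad\mathcal Z=-ih^{-1/2}v_-+i\sum_j\bar a_j\ell_jv_+ .
\]
We have $|v_+|+|\mathcal Z|\leq C_Th^{-1/2}\langle y\rangle\fe^{1/2}$. The commutators with the cutoff are supported where $h^{-1/2}\leq|y|^4$, so they can be included in $\cR_1$ and $\cR_2$.
\end{proof}

We describe the kernel of $d_s$ by the short-time Fourier transform
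\[
(V_g\phi)(y)=\frac1{\sqrt{2\pi}}\int e^{i\xi y_2}g(y_1-\xi)\phi(\xi)\dd\xi .
\]
The map $\phi\otimes g\mapsto V_g\phi$ extends to a unitary map from $L^2(\RR)\otimes L^2(\RR)$ onto $L^2(\RR^2)$. It turns $d_s$ into the operator $\mathsf d_s=-in_1\partial_t-n_2t$ acting on $g=g(t)$. Let $g_s$ be the $L^2$-normalized positive multiple of $\exp(\frac{in_2}{2n_1}t^2)$, which spans $\ker\mathsf d_s$, and put $V_s=V_{g_s}$. Then $V_s$ is an isometry onto $\ker d_s$, and
\begin{equation}\label{eq.gap}
V_s^*d_s^*=0,\qquad2\beta\,\|(1-V_sV_s^*)v\|^2\leq\|d_sv\|^2 .
\end{equation}
The Gaussians $|g_s|^2$ and $|\hat g_s|^2$ have variances $|n_1|^2/2\beta\asymp\rho_1^2$ and $|n_2|^2/2\beta\asymp\rho_2^2$. By Plancherel's theorem,
\begin{equation}\label{eq.marg}
\begin{aligned}
\int|V_s\phi|^2\dd y_2&=\int|g_s(t)|^2|\phi(y_1-t)|^2\dd t,\\
\int|V_s\phi|^2\dd y_1&=\int|\hat g_s(t)|^2|\hat\phi(t-y_2)|^2\dd t .
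\end{aligned}
\end{equation}

\subsection{The uncertainty estimate}

A set $Y\subset\RR$ is \emph{$\nu$-porous on scales $\alpha_0$ to $\alpha_1$} if every interval $I$ with $\alpha_0\leq|I|\leq\alpha_1$ contains an interval of length $\nu|I|$ disjoint from $Y$. We use the fractal uncertainty principle of \cite{BD}, in the version for unbounded sets.

\begin{theorem}[{\cite{BD}, \cite[Section 2.4]{DJN}}]\label{thm.fup}
For each $\nu\in(0,1)$ there are $C,\beta_0>0$ with the following property. If $0<\hbar\leq1$ and $Y_1,Y_2\subset\RR$ are $\nu$-porous on scales $\hbar$ to $1$, then
$\|\one_{Y_2}\mathcal F_\hbar\one_{Y_1}\|_{L^2\to L^2}\leq C\hbar^{\beta_0}$,
where $\mathcal F_\hbar\phi(t)=(2\pi\hbar)^{-1/2}\int e^{-it\xi/\hbar}\phi(\xi)\dd\xi$.
\end{theorem}

If $Y_1$ and $Y_2$ are $\nu$-porous on all scales, it follows that
\begin{equation}\label{eq.fup}
\|\one_{Y_2(\delta_2)}\mathcal F_1\one_{Y_1(\delta_1)}\|\leq C(\delta_1\delta_2)^{\beta_0}\qquad\text{for all }\delta_1,\delta_2>0 .
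\end{equation}
Indeed, put $\hbar=16\delta_1\delta_2/\nu^2$; there is nothing to prove if $\hbar>1$. Dilate $Y_1(\delta_1)$ by $4\delta_2/\nu$ and $Y_2(\delta_2)$ by $4\delta_1/\nu$. The resulting sets are $\frac\nu2$-porous on scales $\hbar$ to $1$, and $\mathcal F_1$ becomes $\mathcal F_\hbar$.

\begin{lemma}\label{lem.smooth}
Let $\cK_s=\{y:\ |y|\leq R,\ F(s,y)\in K(M\sqrt h)\}$. For $h$ small enough and all $\phi\in L^2(\RR)$,
\[
\int_{-T}^T\|\one_{\cK_s}V_s\phi\|^2\dd s\leq C_M\|\phi\|^2 .
\]
\end{lemma}

The point is that $C_M$ depends neither on $T$ nor on $R$.

\begin{proof}
Parametrize the local unstable curve $W^\ru(z)$ by $t\mapsto z+te^\ru+O(t^2)$ with constant speed. Let $Y_1$ be $h^{-1/2}$ times the set of parameters of the points of $K$. Define $Y_2$ in the same way from $W^\rs(z)$ and $e^\rs$. By Lemma \ref{lem.porous}, both sets are $\nu$-porous on all scales. We claim that
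\begin{equation}\label{eq.incl}
\cK_s\subset Y_1(CM\rho_1(s))\times Y_2(CM\rho_2(s)).
\end{equation}
Let $y\in\cK_s$. Some field line in $K$ passes through a point $F(s,y')$ with $|y_j-y_j'|\leq CM\rho_j(s)$. By \eqref{eq.lines} it also passes through a point $z'=F(0,y'+o(1))$. The weak stable surface of $z'$ meets $W^\ru(z)$ at a point of $K$ at distance $O(\sqrt h)$ from $z$, by property (H2) of Appendix \ref{app.dyn}. At this scale, that surface is within $o(\sqrt h)$ of the plane $z'+\RR b(z)+E^\rs(z)$, by (H1). So $\dist(y_1',Y_1)=o(1)$, and likewise $\dist(y_2',Y_2)=o(1)$. This proves \eqref{eq.incl}.

Let $Q_s=\one_{\cK_s}V_s$. Take $s\geq s'$, $N=s-s'$, and put $\delta_1=(CM+N)\rho_1(s)$ and $\delta_2=(CM+N)\rho_2(s')$. By \eqref{eq.incl} and \eqref{eq.marg},
\[
\|Q_s(1-\one_{Y_1(\delta_1)})\|+\|Q_{s'}\mathcal F_1^*(1-\one_{-Y_2(\delta_2)})\|\leq Ce^{-cN^2}.
\]
Together with \eqref{eq.fup} and \eqref{eq.rho}, this gives
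\[
\|Q_sQ_{s'}^*\|\leq Ce^{-cN^2}+C\big((CM+N)^2e^{-cN}\big)^{\beta_0}.
\]
The right side is integrable in $N$. If $\mathsf Q\phi=(Q_s\phi)_{|s|\leq T}$, Schur's test applied to $\mathsf Q\mathsf Q^*$ shows that $\|\mathsf Q\|^2\leq C_M$.
\end{proof}

\subsection{Estimate in one flux tube}

\begin{lemma}\label{lem.tube}
Let $\chi(y)=e^{-|y|/R}$. For $h$ small enough,
\[
\int_{-T}^T\int_{\cK_s}|u\circ F|^2\leq\iint_\cD\chi\,\Big[\Big(\frac{C_M}T+\frac{C_T}{R^2}\Big)|u|^2+C_{T,R}\,\fr\Big]\circ F .
\]
\end{lemma}

\begin{proof}
Let $\cE^2=\iint_\cD\chi\,\fr\circ F$. Since $\langle y\rangle^{10}\chi^2\leq C_R\chi$, Lemma \ref{lem.model} shows that the norms of $\chi v_-$, $\chi\cR_1$ and $\chi\cR_2$ in $L^2(\cD)$ are at most $C_{T,R}\cE$.

The derivative $\partial_sg_s$ is a polynomial times $g_s$, and $\|g_s\|=1$. So $\partial_sg_s=i\alpha g_s+\mathsf d_s^*\tilde g_s$, where $\alpha(s)$ is real and $\tilde g_s$ is again a polynomial times $g_s$. Put $\phi(s)=V_s^*w(s)$. By Lemma \ref{lem.model} and \eqref{eq.gap},
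\[
\phi'=(\kappa-i\alpha)\phi+V_s^*\cR_2+V_{\tilde g_s}^*\cR_1 .
\]
Choose $s_0$ with $\|\chi w(s_0)\|^2\leq\frac1{2T}\|\chi w\|^2_{L^2(\cD)}$, and let $m(s)=\exp\int_{s_0}^s(\kappa-i\alpha)$. Then $|m(s)|^2=\beta(s)/\beta(s_0)\asymp1$, and
\begin{equation}\label{eq.duhamel}
V_sV_s^*w(s)=m(s)V_sV_{s_0}^*w(s_0)+\int_{s_0}^s\frac{m(s)}{m(t)}V_s\big(V_t^*\cR_2(t)+V_{\tilde g_t}^*\cR_1(t)\big)\dd t .
\end{equation}

Each operator $\mathsf K$ of the form $V_sV_t^*$ or $V_sV_{\tilde g_t}^*$ has an integral kernel bounded by $C_Te^{-c_T|y-y'|^2}$. Also $|\chi(y)/\chi(y')-1|\leq R^{-1}|y-y'|e^{|y-y'|}$. By Schur's test, $\|\chi\mathsf K\chi^{-1}-\mathsf K\|\leq C_T/R$. Moreover, by \eqref{eq.gap},
\[
\|(1-V_sV_s^*)\chi w(s)\|\leq C\|\chi\cR_1(s)\|+C_TR^{-1}\|\chi w(s)\| .
\]
Multiply \eqref{eq.duhamel} by $\chi$ and commute $\chi$ with these operators. With $\phi_0=V_{s_0}^*(\chi w(s_0))$, we obtain
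\[
\|\chi w-m(s)V_s\phi_0\|_{L^2([-T,T]\times\RR^2)}\leq C_TR^{-1}\|\chi w\|_{L^2(\cD)}+C_{T,R}\cE .
\]
By Lemma \ref{lem.smooth}, the integral of $|m(s)V_s\phi_0|^2$ over $\{y\in\cK_s\}$ is at most $C_M\|\phi_0\|^2\leq C_MT^{-1}\|\chi w\|^2_{L^2(\cD)}$. To conclude, note that $\chi\geq e^{-1}$ and $|u\circ F|^2=|w|^2+|v_-|^2$ for $|y|\leq R$.
\end{proof}

\subsection{End of the proof}

Let $\rho=R\sqrt h$, and let $(z_i)$ be a maximal $c\rho$-separated subset of $K$, with $c$ small. For $x\in\RR^3$ and $j\geq1$, let $N_j(x)$ be the number of triples $(i,s,y)$ such that $(s,y)\in\cD$, $|y|\leq jR$ and $F_{z_i}(s,y)=x$. By \eqref{eq.lines}, these triples correspond to the crossings of the discs $F_{z_i}(0,\cdot)$ by the field line of $x$, at the time $-s+o(1)$ and at the coordinate $y+o(1)$.

An arc of unit length has at most $Cj^2/\rho$ of the points $z_i$ within distance $Cj\rho$, and it crosses each disc a bounded number of times. Hence $N_j(x)\leq Cj^2T/\rho$, and the sum of $\chi(y)$ over all triples is at most $CT/\rho$.

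Now let $x\in K(M\sqrt h)$. If $R$ is large in terms of $T$ and $M$, the arc $\Phi_{[-T,T]}(x)$ stays in $K(c\rho)$. Each of its points is then within $2c\rho$ of some $z_i$. So the line crosses the corresponding disc, with $|y|\leq R/2$, within a time $C\rho$ of that point. Hence $N_1(x)\geq T/(C\rho)$.

The Jacobian of $F$ is $hJ/\beta\asymp h$. Summing Lemma \ref{lem.tube} over $i$ and changing variables, we get
\[
\int_{K(M\sqrt h)}|u|^2\leq\frac{C_M}T+\frac{C_T}{R^2}+C_{T,R}\int\fr .
\]
Let $h\to0$, then $R\to\infty$, then $T\to\infty$.\qed

\appendix

\section{Hyperbolic dynamics}\label{app.dyn}

Let $K\subset\Omega$ be nonempty and hyperbolic. The sets of complete field lines contained in $\overline\Omega(\eps)$ decrease to $K$ as $\eps\to0$. For small $\eps$ they therefore lie in $\Omega$, and so equal $K$. Shrinking $\mathcal N$ and $\supp\chi_0$, we may assume that every complete field line in $\supp\chi_0$ lies in $K$. In particular $K$ is locally maximal. We use the following standard properties of locally maximal hyperbolic sets; see \cite{FH}.

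\begin{enumerate}[label=(H\arabic*)]
\item Through each $z\in K$ pass local stable and unstable curves $W^\rs(z)$ and $W^\ru(z)$. The flow sweeps them into weak stable and unstable surfaces $W^{0\rs}(z)$ and $W^{0\ru}(z)$. All depend continuously on $z$ in the $C^2$ topology. The map $\Phi_t$, $t\geq0$, has uniformly bounded distortion on unstable arcs whose image has bounded length.
\item For nearby $z,z'\in K$, the curve $W^\ru(z)$ meets $W^{0\rs}(z')$ at a point of $K$ at distance $O(|z-z'|)$ from $z$.
\item A point whose past orbit stays close to $K$ lies on $W^\ru(z)$ for some nearby $z\in K$.
\item Every ergodic invariant probability measure on $K$ is a weak limit of measures carried by closed lines in $K$.
\end{enumerate}
The analogous statements hold in reversed time. The function $\ln\|\dd\Phi_t|_{E^\ru}\|$ is the integral of a continuous function along the orbit. By (H4), this function has mean at least $\mu$ for every invariant probability measure. By compactness and conservation of $\dd A$, for each $\mu''<\mu$,
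\begin{equation}\label{eq.rate}
\|\dd\Phi_t|_{E^\rs}\|+\|\dd\Phi_{-t}|_{E^\ru}\|\leq C_{\mu''}e^{-\mu''t}\qquad(t\geq0).
\end{equation}

\subsection{Porosity}

\begin{lemma}\label{lem.porous}
There is $\nu>0$ such that, for all $z\in K$, the sets $K\cap W^\ru(z)$ and $K\cap W^\rs(z)$, identified with subsets of $\RR$ by arc length, are $\nu$-porous on all scales.
\end{lemma}

\begin{proof}
We first show, by the classical argument that excludes attractors \cite{BR}, that $K$ contains no unstable arc. Otherwise, let $K'$ be the set of points whose whole unstable curve lies in $K$. It is compact and invariant. It is nonempty, since it contains the $\omega$-limit set of an interior point of the arc. As $K'$ is a union of weak unstable surfaces, the curves $W^\rs(z)$, $z\in K'$, cover an open neighborhood $\mathcal U$ of $K'$. Then $\Phi_t(\mathcal U)\subset K'(Ce^{-ct})$. By invariance of $|B|\,\dd x$, the open set $\mathcal U\setminus K'$ has measure zero, so it is empty. Thus $K'$ is open and compact in $\RR^3$, which is absurd.

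By compactness, every unstable arc of a fixed length $\eps_0$ that meets $K$ contains a subarc of some fixed length that misses $K$. A shorter arc meeting $K$ can be flowed until its length is $\eps_0$, and the gap can be pulled back by bounded distortion. This gives porosity on scales up to $\eps_0$. Larger scales follow, because the curves $W^\ru(z)$ have bounded length. The stable case is symmetric.
\end{proof}

\subsection{Proof of Lemma \ref{lem.escape}}

Let $\Gamma^\rs$ and $\Gamma^\ru$ be the sets of points whose $\Phi$-orbit tends to $K$ as $t\to+\infty$ and as $t\to-\infty$. Let $d_\rs$ and $d_\ru$ be the distances to these sets. Since the sets are invariant, $|Xd_\rs|\leq Cd_\rs$ and $|Xd_\ru|\leq Cd_\ru$.

\emph{Step 1.} If $y\in\Gamma^\ru$ is close to $K$, then its whole past orbit is close to $K$. Otherwise there would be $y_n\in\Gamma^\ru$ tending to $K$ whose past orbits first reach a fixed small distance $\eps$ from $K$ at points $z_n=\Phi_{-t_n}(y_n)$, with $t_n\to\infty$. A limit point of $(z_n)$ would lie outside $K$ and have its complete field line in $\supp\chi_0$, which is impossible.

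By (H3), near $K$ the set $\Gamma^\ru$ is therefore the union of the surfaces $W^{0\ru}(z)$. Likewise, $\Gamma^\rs$ is the union of the surfaces $W^{0\rs}(z)$. By (H2) and transversality, $\dist(\cdot,K)\leq C(d_\rs+d_\ru)$ near $K$.

For $x$ near $K$, we can write $x=y+v$ with $z\in K$ near $x$, $y\in W^{0\ru}(z)$, $v\in E^\rs(z)$ and $|v|\leq Cd_\ru(x)$. For fixed $T$, we then have
\[
d_\ru(\Phi_Tx)\leq|\Phi_Tx-\Phi_Ty|\leq\big(\|\dd\Phi_T|_{E^\rs(z)}\|+o(1)\big)|v|\qquad\text{as }x\to K .
\]
Fix $\mu_1\in(\mu',\mu)$. By \eqref{eq.rate}, and by symmetry, there are $T$ and an open neighborhood $\mathcal U$ of $K$ on which
\[
d_\ru\circ\Phi_T\leq e^{-\mu_1T}d_\ru,\qquad d_\rs\circ\Phi_T\geq e^{\mu_1T}d_\rs .
\]

\emph{Step 2.} Following \cite{SZ}, put $g=\ln(d_\rs+\delta)-\ln(d_\ru+\delta)$, and let $G_0=\frac1T\int_0^Tg\circ\Phi_t\,\dd t$. On $\overline\Omega$ we have $|G_0|\leq|\ln\delta|+C$, $|\nabla G_0|\leq C/\delta$ and $|XG_0|\leq C$. Moreover
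\[
T\,XG_0=\ln\frac{d_\rs\circ\Phi_T+\delta}{d_\rs+\delta}+\ln\frac{d_\ru+\delta}{d_\ru\circ\Phi_T+\delta}.
\]
On $\mathcal U$ both terms are nonnegative. If $N$ is large, the first is at least $\mu'T$ when $d_\rs\geq N\delta$, and the second is at least $\mu'T$ when $d_\ru\geq N\delta$. So $XG_0\geq0$ on $\mathcal U$, and $XG_0\geq\mu'$ on $\mathcal U\setminus K(C\delta)$.

\emph{Step 3.} Let $\chi$ be a cutoff supported in $\mathcal N$ and equal to $1$ near $\overline\Omega$. By compactness there is $\ell$ such that each point of $\overline\Omega\setminus\mathcal U$ leaves $\supp\chi$ within time $\ell$, forwards or backwards. By Lemma \ref{lem.clock}, $XG_{\chi,\ell}\geq0$ on $\Omega$ and $XG_{\chi,\ell}\geq\frac12$ on $\Omega\setminus\mathcal U$. The function $G=G_0+C'G_{\chi,\ell}$, with $C'$ large and independent of $\delta$, has all the required properties.\qed

\section{Solids of revolution}

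We prove Proposition \ref{prop.torus}. Here $b=\pm e_\vartheta$. Write $u=\varrho^{-1/2}e^{-i\vartheta\sigma_3/2}e^{im\vartheta}v(\varrho,x_3)$, with $m\in\ZZ+\frac12$. On such spinors $D$ acts as
\[
D_m=D'+\frac{h\kappa}\varrho\sigma_2,\qquad D'=\sigma_1\Pi_\varrho+\sigma_3\Pi_3,\qquad\kappa=m-\frac{\mathsf F}{2\pi h},
\]
in $L^2(\dd\varrho\,\dd x_3)$. The operator $\cP_h$ is the direct sum of the Dirichlet realizations of the $D_m^2$. Let $\kappa_0=\min_m|\kappa|\leq\frac12$.

The operator $D'$ is a planar Dirac operator with non-vanishing field. Near any point of the meridian section, take a solution of $\Delta\phi=|B|$ with a strict minimum at that point. Cutting off the local zero mode of modulus $e^{-\phi/h}$ gives a spinor with $\|D'v\|=O(e^{-c/h})\|v\|$. Using $k$ such spinors with disjoint supports, located where $\varrho$ is close to $\varrho_{\max}$, we obtain $\lambda_k\leq h^2(\kappa_0^2/\varrho_{\max}^2+o(1))$.

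Conversely, let $v$ be the normalized profile of a ground state lying in a single mode $m$. Expanding the square,
\[
\lambda_1=\|D'v\|^2+h^2\kappa^2\|\varrho^{-1}v\|^2-h^2\kappa\langle v,\varrho^{-2}\sigma_3v\rangle .
\]
The matrix $\sigma_3$ exchanges the eigenspaces of $\sigma_2$. So the last scalar product is $O(\sqrt h)$, by Lemma \ref{lem.spin}. Hence
\[
h^{-2}\lambda_1\geq\kappa^2/\varrho_{\max}^2-C|\kappa|\sqrt h\geq\kappa_0^2/\varrho_{\max}^2-o(1).\qed
\]

\end{document}
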